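\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}\newcommand\VV{\mathbb V}
\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}\newcommand\cO{\mathcal O}\newcommand\cP{\mathcal P}
\newcommand\cX{\mathcal X}\newcommand\cY{\mathcal Y}\newcommand\cZ{\mathcal Z}
\newcommand\Ms{\mathscr M}\newcommand\Ds{\mathscr D}
\newcommand\Sg{\mathfrak S}\newcommand\Bg{\mathfrak B}
\newcommand\Per{\operatorname{Per}}\newcommand\Nm{\operatorname{Nm}}
\newcommand\reg{\mathrm{reg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

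\begin{document}
\title{Period maps and a Torelli theorem for Bogomolov--Guan manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bogomolov--Guan manifolds are simply connected and holomorphically symplectic, but not K\"ahler. Kurnosov and Verbitsky proved a local Torelli theorem for them. We prove the global one and describe the general deformation. We also show that the marking is indispensable: a general Hodge structure is shared by infinitely many bimeromorphic equivalence classes.
\end{abstract}
\maketitle

\section*{Introduction}
Guan \cite{guan} found, in every even dimension $2n\ge 4$, simply connected compact complex manifolds which carry a holomorphic symplectic form but no K\"ahler metric. Bogomolov \cite{bog} obtained them from the Hilbert schemes of a Kodaira surface. Kurnosov and Verbitsky \cite{kv} showed that they satisfy the local Torelli theorem, just as hyperk\"ahler manifolds do. This raises the question whether the global Torelli theorem \cite{verb} survives as well. As far as we know this has remained open: the work on the geometry and the Hodge theory of these manifolds \cite{bkky, kr} does not describe their deformations in the large. The usual tools are missing here. The period domain contains no compact curve, so there are no twistor families, and there is no K\"ahler form with which to bound the volume of the graph of an isomorphism.

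We show that the answer is yes. Consider the moduli space of marked symplectic manifolds for which the local Torelli theorem holds, and take a connected component which contains a Bogomolov--Guan manifold. \emph{Two of its points have the same period precisely when they are inseparable, and its separated quotient is a dense open subset of the period domain} (Theorem \ref{thm:main}). Its general member is obtained by regluing the Lagrangian fibration which Debarre \cite{deb} attached to an abelian surface with a polarization of type $(1,n+1)$. The analogy with the K\"ahler case ends when the marking is dropped. There the Hodge structure on $H^2$ leaves only finitely many bimeromorphic classes in a deformation class. Here it leaves infinitely many, and the monodromy group has infinite index in the orthogonal group (Theorem \ref{thm:unmarked}).

The proof has two parts. We first use regluing to construct a section of the period map over a dense open subset of the period domain. We then show that the image of this section is dense. For this we undo the regluing on a general member of the moduli space. That produces projective manifolds, for which isomorphisms can be continued analytically; we use this principle in the form given to it by Looijenga \cite{loo}.

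The regluing construction is the Shafarevich--Tate twist, studied in this setting by Markman \cite{mark:lag}, Verbitsky \cite{verb:deg} and Abasheva--Rogov \cite{ar}. Our computation of the twists by means of the universal curve follows the pattern of \cite{mark:lag}, which treats curves on a $K3$ surface. Abasheva \cite{aba} studied the twists that are not K\"ahler, and announced that the original Bogomolov--Guan manifolds are twists of generalized Kummer varieties (see the introduction of \cite{kr}). Since we need that statement, we include a proof of it.

\section{Lagrangian fibrations and the twisting construction}
Throughout, $n\ge 2$, $N:=n+1$, $B:=\PP^n$, and $h\in H^2(B;\ZZ)$ is the hyperplane class. A \emph{family} is a proper holomorphic submersion. A \emph{symplectic form} is a closed nondegenerate holomorphic $2$-form. Sheaves and torsors are taken in the classical topology.

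\subsection*{Flows and cores}
A \emph{Lagrangian family} over a complex manifold $T$ is a family $\cY\to T$ of $2n$-folds, with a relative symplectic form $\sigma$ and a flat $T$-morphism $\varphi:\cY\to B\times T$ whose fibers are connected and whose smooth fibers are Lagrangian. We put $f:=\varphi^*h$ and write $\Omega_B$ for the pull-back of $\Omega^1_B$ to $B\times T$.

A local section $\xi$ of $\Omega_B$ determines a vector field $v_\xi$, whose contraction with $\sigma$ is $\varphi^*\xi$. These fields are tangent to the fibers of $\varphi$ and commute. We call the time one map $\exp\xi$ of $v_\xi$ a \emph{flow}. By Cartan's formula,
\begin{equation}\label{eq:cartan}
(\exp\xi)^*\sigma=\sigma+\varphi^*d\xi ,
\end{equation}
and this remains true if $\xi$ is only a $C^\infty$ form of type $(1,0)$. The flows make up a sheaf $\cF$, and we define $\Gamma$ by the exact sequence
\[
0\to\Gamma\to\Omega_B\to\cF\to 0 .
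\]
The orbits of the flows in the locus $\cY^{\rm sm}$ where $\varphi$ is submersive are the connected components of the fibers of $\cY^{\rm sm}\to B\times T$. In particular, the smooth fibers are tori.

Suppose that $a$ is a local section of $\varphi$. Then $\xi\mapsto(\exp\xi)a$ is a local isomorphism from the total space of $\Omega_B$ to $\cY$. A flow which fixes $a$ fixes its open orbit and so is the identity. Hence $\Gamma$ is the sheaf of sections of the preimage of $a$, which is \'etale over $B\times T$. It follows that $\Gamma$ is compatible with restriction to $B\times\{t\}$. Also, every vertical vector field over the domain of $a$ is some $v_\xi$: it agrees with one along $a$, and therefore on the smooth fibers.

Let $\Pi$ be the sheaf of sets of local sections of $\varphi$ modulo flows. Its stalks are the sets of connected components of the fibers of $\cY^{\rm sm}$. We call a global section of $\Pi$ a \emph{core}. So a core is an $\cF$-torsor which consists of local sections of $\varphi$. Since $B$ is compact, a core of one member of the family extends to the nearby members.

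\subsection*{Twists}
A \emph{translation} is an automorphism of $\cY$ over an open subset of $B\times T$ which acts on every smooth fiber as a translation. If $P$ is a torsor under a sheaf of translations, then regluing $\cY$ with a cocycle for $P$ gives a family $\cY^P$ with a map to $B\times T$, the \emph{twist} of $\cY$ by $P$. A twist by an $\cF$-torsor does not change $\Pi$. If $S$ is a core, then $\cY^{-S}$ has a section, and twisting it by $S$ gives back $\cY$.

Choose local $(1,0)$-forms $\beta_i$ on $B$ with holomorphic differences, such that $d\beta_i$ is the Fubini--Study form representing $h$. The cocycle $(\beta_i-\beta_j)$ identifies $H^1(B,\Omega^1_B)$ with $\CC$. We denote the $\cF$-torsor defined by $u\in\CC$ also by $u$. Finally, $H^2_0(\cY)\subset H^2(\cY;\QQ)$ is the subspace of classes which vanish on every fiber of $\varphi$. For $\cF$-torsors, the following lemma is in essence in \cite{ar}.

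\begin{lemma}\label{lemma:twist}
Let $\cX$ be a Lagrangian family of simply connected manifolds for which $\varphi$ has a section $a$. Let $P$ be a torsor under a sheaf of translations which contains $\cF$.
\begin{enumerate}
\item[(i)] The twist $\cX^P$ is a Lagrangian family for a unique form $\sigma_P$ which locally has the shape $\sigma+\varphi^*\vartheta$. It has the same flows as $\cX$.
\item[(ii)] A local section of $R^1\varphi_*\QQ$ which vanishes on the smooth fibers is zero. If $T$ is a point or a ball, then $f\neq0$ on $\cX^P$ and there are natural isomorphisms
\[
H^2_0(\cX^P)/\QQ f\cong H^1(B\times T,R^1\varphi_*\QQ)\cong H^2_0(\cX)/\QQ f .
\]
\item[(iii)] Let $T$ be a point and suppose that $[\sigma]\in H^2_0(\cX)\otimes\CC$. Then $[\sigma_P]$ corresponds to $[\sigma]$ under these isomorphisms. In the family $(\cX^{P+u})_{u\in\CC}$ we have $[\sigma_{P+u}]=[\sigma_P]+uf$.
\end{enumerate}
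\end{lemma}
\begin{proof}
Off the discriminant, a translation $\tau$ is locally a flow. So by \eqref{eq:cartan}, $\tau^*\sigma-\sigma$ is the pull-back of the closed form $a^*(\tau^*\sigma-\sigma)$. A cocycle for $P$ thus yields a cocycle of closed relative $2$-forms on $B\times T$. Since $H^1(B,\Omega^2_B)$, $H^0(B,\Omega^2_B)$ and $H^0(B,\Omega^3_B)$ vanish, this is the coboundary of a unique cochain, and that cochain is closed. This proves (i).

Let $U\subset B\times T$ be a ball, let $U'\subset U$ be the complement of the discriminant, and suppose that $x\in H^1(\cX_U;\QQ)$ vanishes on the smooth fibers. Over $U'$ it is then the pull-back of $a^*x$, which is zero. As $\pi_1(\cX_{U'})\to\pi_1(\cX_U)$ is onto, $x=0$. So translations act trivially on $R^1\varphi_*\QQ$, and this sheaf is the same for $\cX$ and $\cX^P$. When $T$ is a point or a ball it has no global sections, because $\cX$ is simply connected and has a section. Since $H^3(B\times T;\QQ)=0$, (ii) follows from the Leray spectral sequence.

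In case (iii), write $\sigma=d\lambda_i$ over the members of a sufficiently fine covering of $B$. The image of $[\sigma]$ is represented by the cocycle $(\lambda_i-\lambda_j)$. That of $[\sigma_P]$ is represented, up to forms pulled back from $B$, by $(\lambda_i-\tau_{ij}^*\lambda_j)$, where $(\tau_{ij})$ is a cocycle for $P$. On a smooth fiber $\lambda_j$ is closed and cohomologous to $\tau_{ij}^*\lambda_j$, so the two cocycles agree by (ii). Finally, the maps $\exp(u\beta_i)$ glue to a diffeomorphism $\cX^P\to\cX^{P+u}$, and \eqref{eq:cartan} gives the last assertion.
\end{proof}

\section{Abelian surfaces and their twisted fibrations}\label{sect:debarre}

\subsection*{The Debarre fibration}
Let $W=\ZZ^4$ and let $\eta\in\wedge^2W$ be of type $(1,N)$. Let $\cA\to\Sg$ be the universal family, over Siegel space, of abelian surfaces $A_t$ with $H^1(A_t;\ZZ)=W$ that are polarized by $\eta$. The lattice $\Lambda:=\eta^\perp\subset\wedge^2W$ has signature $(2,3)$. Choose a generator $\sigma_t\in\Lambda_\CC$ of $H^{2,0}(A_t)$ which depends holomorphically on $t$. Then $t\mapsto[\sigma_t]$ identifies $\Sg$ with one of the two components of the period domain of $\Lambda$.

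We represent $\eta$ by a symmetric line bundle on $\cA$. As $\Sg$ is Stein and contractible, we can identify the bundle of its linear systems with $B\times\Sg$. The locus where $\eta$ is a sum of two nonzero effective classes is a locally finite union of Humbert surfaces, so its complement $\Sg^\circ$ is connected and Stein. From now on we work over $\Bg:=B\times\Sg^\circ$. The universal curve $c:\cC\to\Bg$ then has integral fibers. The linear systems have no base points \cite[\S10.1]{bl}, so that $\cC_t\subset A_t\times B$ is a $\PP^{n-1}$-bundle over $A_t$.

Let $J\subset\bar J$ be the Jacobian and the compactified Jacobian of $c$. The latter is flat over $\Bg$ with integral fibers, and $J$ is the locus where it is smooth over $\Bg$ \cite{aik, mrv}. Summation of divisors is a homomorphism $\Nm:J\to\cA$, which extends to $\bar J$. Let $\cP\subset J$ and $\cX\subset\bar J$ be the preimages of the zero section. The composite $\hat\cA\to J\to\cA$, where $\hat\cA$ is the dual family, is an isogeny. Hence $\cX\times_{\Sg^\circ}\hat\cA\to\bar J$ is an \'etale covering. So $\varphi:\cX\to\Bg$ is flat with reduced fibers, $\cX^{\rm sm}=\cP$, and $X_t\smallsetminus\cP_t$ has codimension $\ge2$ in $X_t$.

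By \cite{deb} and \cite[Thm.\ 0.2]{yos}, $\cX\to\Sg^\circ$ is a projective Lagrangian family of hyperk\"ahler manifolds of generalized Kummer type. Moreover, the Mukai homomorphism is a Hodge isometry from the orthogonal complement of $(0,\eta,-N)$ in $H^{\rm ev}(A_t;\ZZ)$ onto $H^2(X_t;\ZZ)$. Under it, $f$ corresponds to $\pm(0,0,1)$. So $f$ is primitive and isotropic, it has inner product $1$ with some integral class, and
\[
f^\perp=\ZZ f\oplus\Lambda .
\]
We normalize the symplectic form of $X_t$ so that its class is $\sigma_t$. The restriction of the Mukai image of $x$ to the fiber over a curve $C$ only depends on the restriction of $x$ to the topological $K$-theory of $C$, that is, on its rank and its degree on $C$. It follows that $H^2_0(X_t)=f^\perp\otimes\QQ$.

The local sections of $\cP$ are exactly the translations of $\cX$, and $\Omega_B$ is the Lie algebra of $\cP$. If $P$ is a $\cP$-torsor, then $(\cX^P)^{\rm sm}=P$. In particular, \emph{a section of $\cX^P$ is the same thing as a trivialization of $P$}.

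\subsection*{The type of a torsor}
Put $\VV:=R^1c_*\ZZ$. The sequence $0\to\VV\to\operatorname{Lie}J\to J\to0$ assigns to a $J$-torsor a Chern class in $H^2(\Bg,\VV)$. Since $\operatorname{Lie}J=\Omega_B\oplus\operatorname{Lie}\hat\cA$, we have
\begin{equation}\label{eq:lie}
H^1(\Bg,\operatorname{Lie}J)=H^1(\Bg,\Omega_B)=\cO(\Sg^\circ),\qquad H^2(\Bg,\operatorname{Lie}J)=0 .
\end{equation}
For $w\in W$ consider the class $\delta_w:=w(h-\eta)\in H^3(\cC;\ZZ)$. The class of $\cC$ in $\cA\times B$ is $h+\eta$. So for $x=1$ and for $x\in W$ we find
\begin{equation}\label{eq:gysin}
c_*(\delta_wx)=\int_{A} wx\,(h^2-\eta^2)=0 .
\end{equation}
In the Leray spectral sequence of $c$ we have $R^2c_*\ZZ=\ZZ$, and the corresponding edge map is $c_*$. As $\eta$ is primitive, the generator of $R^2c_*\ZZ$ comes from $\wedge^2W$, so no nonzero differential leaves that row. By \eqref{eq:gysin} with $x=1$, the class $\delta_w$ therefore determines an element $\kappa_w\in H^2(\Bg,\VV)$. We say that a $\cP$-torsor, on $\Bg$ or on some $B\times\{t\}$, has \emph{type} $w$ if the induced $J$-torsor has Chern class $\kappa_w$.

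We denote by $\iota$ the involution which $-1_\cA$ induces on $\Bg$, $\cC$, $J$ and $\cX$.

\begin{proposition}\label{prop:type}
\emph{(i)} For every $w\in W$ there is a $\cP$-torsor $P_w$ of type $w$ on $\Bg$ such that a positive multiple of $P_w+\iota^*P_w$ is trivial.

\emph{(ii)} For $t\in\Sg^\circ$, every $\cP_t$-torsor on $B$ has a unique type, and the resulting sequence $\CC\to H^1(B,\cP_t)\to W\to0$ is exact.
\end{proposition}
\begin{proof}
By \eqref{eq:lie} there is a $J$-torsor $R$ with Chern class $\kappa_w$. Since $\iota^*\kappa_w=-\kappa_w$, we have $R+\iota^*R=\exp g$ for some $g\in H^1(\Bg,\operatorname{Lie}J)$. Replace $R$ by $R-\exp(g/2)$. Then $2(R+\iota^*R)=\exp(g-\iota^*g)=0$.

The map $\VV\to H_1(A;\ZZ)=\operatorname{Hom}(W,\ZZ)$ induced by $\Nm$ is, up to sign, given by the cup product on the curves. So the Chern class of the $\cA$-torsor $\Nm R$ is $x\mapsto\pm c_*(\delta_wx)$, which is zero by \eqref{eq:gysin}. As $H^1(\Bg,\operatorname{Lie}\cA)=0$, the torsor $\Nm R$ is trivial, and hence $R$ comes from a $\cP$-torsor $P_w$. The kernel of $H^1(\Bg,\cP)\to H^1(\Bg,J)$ is killed by the degree of $\hat\cA\to\cA$. This proves (i).

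Now fix $t$. The map $H^1(B,\cP_t)\to H^1(B,J_t)$ is injective, because $\hat A_t$ maps onto $H^0(B,A_t)=A_t$. The $J_t$-torsors with zero Chern class come from $\CC$. The odd cohomology of $B$ vanishes and $H^4(B;\ZZ)$ embeds in $H^4(\cC_t;\ZZ)$, so the Leray spectral sequence gives
\[
H^2(B,\VV)=H^3(\cC_t;\ZZ)=\wedge^3W\oplus Wh .
\]
If $y+wh$ is the Chern class of a torsor with trivial norm, then for all $x\in W$ we have $0=c_*((y+wh)x)=h\int_A(y+w\eta)x$. This means that $y=-w\eta$, so that the class is $\delta_w$.
\end{proof}

\subsection*{The periods of a twist}
For a $\cP$-torsor $P$ on $\Bg$, Lemma \ref{lemma:twist} shows that the spaces $H^2_0(X_t^P)$ make up a local system on $\Sg^\circ$, which is an extension of $\Lambda_\QQ$ by $\QQ f$. It might have monodromy around the Humbert surfaces. The symmetry in Proposition \ref{prop:type} serves to exclude this.

\begin{proposition}\label{prop:family}
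For every $w\in W$ there is a Lagrangian family $(Y_{w,t,u})$ over $\Sg^\circ\times\CC$, obtained by twisting the pull-back of $\cX$, with the following properties. Its members are all the twists of type $w$ of the $X_t$. The local system $H^2_0(Y_{w,t,u})$ can be identified with the constant system $\QQ f\oplus\Lambda_\QQ$ in such a way that the symplectic form has class $\sigma_t+uf$.
\end{proposition}
\begin{proof}
Let $e(P)\in H^1(\Sg^\circ;\operatorname{Hom}(\Lambda,\QQ))$ be the class of the above extension. For an integer $k\neq0$, multiplication by $k$ is a holomorphic map $P\to kP$. Its source and target are the complements in $\cX^P$ and $\cX^{kP}$ of analytic subsets of codimension $\ge2$. The removal of such a subset does not affect cohomology in degree $\le2$, either globally or locally over the base. So we get a map $H^2_0(X_t^{kP})\to H^2_0(X_t^P)$ which fixes $f$. It induces multiplication by $k$ on $R^1\varphi_*\QQ$, as one checks on the smooth fibers, and hence on $\Lambda_\QQ$. It follows that $e(kP)=k\,e(P)$.

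Since $\iota$ acts trivially on $f$ and on $\Lambda$, we also have $e(\iota^*P)=e(P)$. Now $kP_w=-k\iota^*P_w$ for some $k>0$, and so $e(P_w)=0$. Choose a splitting. By Lemma \ref{lemma:twist}(iii), the symplectic form of $X_t^{P_w}$ has class $\sigma_t+b(t)f$ for some holomorphic function $b$. We take for $Y_{w,t,u}$ the twist of $X_t$ by $P_w+(u-b(t))$.
\end{proof}

\section{Moduli spaces and period maps}

\subsection*{The manifolds of Bogomolov and Guan}
Let $E$ and $F$ be elliptic curves. Let $\Sigma\to E$ be a principal $F$-bundle whose Chern class $\gamma\in H^2(E;H_1(F;\ZZ))=H_1(F;\ZZ)$ is nonzero and divisible by $N$; so $\Sigma$ is a Kodaira surface. Identify $B$ with the linear system $|N\cdot0_E|$ and let $M$ be its preimage in the Douady space $\Sigma^{[N]}$. The group $F$ acts on $M$. Bogomolov \cite{bog} showed that $M/F$ has a covering $Q$ of degree $N^2$, unramified in codimension one, which is a simply connected symplectic manifold. This is a \emph{Bogomolov--Guan manifold}. We fix one and put $H:=H^2(Q;\ZZ)$.

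We need the following facts from \cite{kv} and \cite{kr}. We have $b_2(Q)=6$, $h^{0,1}=0$, $h^{2,0}=1$ and $h^{1,1}=4$. The Kuranishi space is smooth, the symplectic form extends over it, and the period map is an immersion. There is a quadratic form $q$ on $H$ for which $\int_Q\alpha^{2n}$ is a fixed nonzero multiple of $q(\alpha)^n$. It has signature $(2,3)$ and a radical of rank one. The \emph{period domain} $\Ds$ is the connected component of
\[
\{[\sigma]\in\PP(H_\CC): q(\sigma)=0,\ q(\sigma,\bar\sigma)>0\}
\]
which contains the period of $Q$. It has dimension $4$.

\subsection*{The marked moduli space}
A global Torelli theorem presupposes a local one. Let us therefore call a compact symplectic manifold $Y$ \emph{regular} if $h^0(\Omega^2_Y)=1$, $h^1(T_Y)=4$, and $Y$ belongs to a family of symplectic manifolds over a smooth $4$-dimensional base whose period map is an immersion. We do not ask that $Y$ admit a fibration.

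The derivative of the period map kills the kernel of the Kodaira--Spencer map. So the latter is bijective, and the family is complete by the theorem of Kodaira and Spencer. By semicontinuity, the nearby members are regular too. These families are the charts of a complex manifold, possibly non-separated, which parametrizes the regular manifolds $Y$ with a marking $H^2(Y;\ZZ)\cong H$. We denote by $\Ms$ its connected component through $Q$. On its members we have $\sigma^{2n}=0$ and $\int(\sigma+\bar\sigma)^{2n}\neq0$, so that the period map is a local isomorphism
\[
\Per:\Ms\to\Ds .
\]

\subsection*{A section of the period map}
The next proposition links $\Ms$ with the families of Section \ref{sect:debarre}. The first step of its proof is the statement announced by Abasheva.

\begin{proposition}\label{prop:link}
There are arbitrarily small deformations of $Q$ which have a core and are of the form $Y_{w,t,u}$.
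\end{proposition}
\begin{proof}
\emph{Step 1.} Let $M_0\subset(E\times F)^{[N]}$ be the preimage of $B$, and let $K\subset M_0$ be the zero fiber of the summation map $M_0\to F$. This is a generalized Kummer variety, and $K\to B$ is a Lagrangian fibration with the section $D\mapsto D\times\{0\}$. We claim that $Q$ is the twist of $K$ by an $\cF$-torsor.

Let $I\subset E\times B$ be the universal divisor, so that $p:I\to B$ is finite and flat of degree $N$. We also write $F$ for the sheaf of holomorphic maps to $F$. A point of $M_0$ over $D\in B$ is a subscheme of $D\times F$, by the Cayley--Hamilton theorem. So $p_*F$ acts on $M_0$, and $M$ is obtained by regluing $M_0$ with the class $\Sigma_I\in H^1(I,F)=H^1(B,p_*F)$. The summation map is equivariant for the norm $p_*F\to F$, so that the kernel $\mathcal G$ of the norm acts on $K$.

The $F$-bundles on $B$ are classified by their Chern class, and the norm of $\Sigma_I$ has Chern class $\gamma h$. Let $R$ be the $F$-bundle with Chern class $(\gamma/N)h$. Then $\Sigma_I-p^*R$ has trivial norm and so comes from some $s\in H^1(B,\mathcal G)$. Regluing with $p^*R$ does not affect the quotient by $F$, and $M_0/F=K/F[N]$. Hence $M/F=K^s/F[N]$. Since $F[N]$ acts symplectically on $K$, the covering $K^s\to M/F$ is unramified in codimension one. It has the same degree as the simply connected covering $Q$, and so $K^s\cong Q$.

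The exponentials of the trace zero sections of $p_*\cO_I$ act on $K$ as flows. The quotient of $\mathcal G$ by these is the cokernel of the transfer $p_*H_1(F;\ZZ)\to H_1(F;\ZZ)$. Its stalk at $D$ is $H_1(F;\ZZ/m)$, where $m$ is the greatest common divisor of the multiplicities of $D$. So it is an iterated extension of constant sheaves on the loci $\{D\in B: D \text{ is divisible by }d\}$, with $d$ a prime power. Each such locus is homeomorphic to a disjoint union of projective spaces. The quotient therefore has no $H^1$, and $s$ is represented by a cocycle of flows. We denote this $\cF$-torsor also by $s$.

\emph{Step 2.} By Matsushita \cite{mats}, $K$ extends to a Lagrangian family $\cK$ over the hypersurface $T$ of its Kuranishi space along which $f$ stays of type $(1,1)$. If we take $T$ to be a small ball, then $\cK$ has a core and the image of $s$ in $H^2(B,\Gamma)$ extends to $B\times T$. As $H^2(B\times T,\Omega_B)=0$, this extension comes from an $\cF$-torsor. After adding a suitable $u\in\CC$, that torsor restricts to $s$. Twisting $\cK$ by it gives a deformation $(Q_z)_{z\in T}$ of $Q$, in which $Q_z$ is a twist of $K_z$ by an $\cF$-torsor and hence has a core.

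\emph{Step 3.} We show that for a dense set of $z\in T$, the fibration $K_z$ is isomorphic to a twist $X_t^u$ with $t\in\Sg^\circ$ and $u\in\CC$. Then $Q_z$ is the twist of $X_t$ by a $\cP_t$-torsor, and Propositions \ref{prop:type} and \ref{prop:family} finish the proof.

The $X_t^u$ are K\"ahler \cite{sv, aba}. Their periods $[\sigma_t+uf]$ are dense in one of the two components of the hyperplane section $f^\perp$ of the period domain of $X_t$, namely the one on which $f$ lies in the closure of the positive cone. In $H^2(K;\ZZ)$ the class $f$ is induced by a fiber of $E\times F\to E$. So there too it is primitive and isotropic, and has inner product $1$ with some integral class. Any two such vectors differ by a product of Eichler transvections \cite[Prop.\ 3.3]{ghs}, and these are monodromy operators \cite{mark:kum}. Hence some parallel transport operator $H^2(K;\ZZ)\to H^2(X_t;\ZZ)$ takes $f$ to $f$.

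It follows that for a dense set of $z$ we have $\operatorname{Pic}K_z=\ZZ f$ and a parallel transport Hodge isometry from $H^2(K_z;\ZZ)$ to some $H^2(X_t^u;\ZZ)$ which respects $f$. For such a Picard group the K\"ahler cone is the whole positive cone \cite{bouck}. By the Torelli theorem for hyperk\"ahler manifolds (\cite{verb}, \cite[Thm.\ 1.3]{mark:survey}), the isometry is induced by an isomorphism. This respects $f$ and hence the fibrations.
\end{proof}

We fix a deformation as in this proposition, so small that it defines a point of $\Ms$. This also fixes $w$. Since $b_2(Q)=6$, we have $H^2_0(Y_{w,t,u})=H^2(Y_{w,t,u};\QQ)$. We also have $w\neq0$, because a twist of type $0$ is diffeomorphic to $X_t$ and $b_2(X_t)=7$. By Proposition \ref{prop:family} the marking extends over all of $\Sg^\circ\times\CC$, and we get a decomposition $H_\QQ=\QQ f\oplus\Lambda_\QQ$.

The form $q$ vanishes on all the $\sigma_t+uf$, so it is a multiple of the form pulled back from $\Lambda_\QQ$. Hence $(t,u)\mapsto[\sigma_t+uf]$ identifies $\Sg\times\CC$ with $\Ds$. We write $Y_z$ for the marked manifold $Y_{w,t,u}$, where $z=(t,u)\in\Sg^\circ\times\CC$. The period map of this family is an immersion. So $Y_z$ is regular unless $z$ lies in the analytic subset where $h^0(\Omega^2)>1$ or $h^1(T)>4$. The complement $\Ds^\reg$ of that subset is nonempty, and therefore connected and dense. We thus find:

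\begin{corollary}\label{cor:section}
The map $z\mapsto Y_z$ is a holomorphic section of $\Per$ over a dense open subset $\Ds^\reg\subset\Ds$. $\square$
\end{corollary}

We denote its image by $G$. This is an open subset of $\Ms$.

\section{The Torelli theorem}

\begin{theorem}[A Torelli theorem for Bogomolov--Guan manifolds]\label{thm:main}
Two points of $\Ms$ have the same period if and only if they are inseparable. The period map identifies the separated quotient of $\Ms$ with a dense open subset of $\Ds$. For $z$ outside a meagre subset of $\Ds$, the fiber $\Per^{-1}(z)$ consists of the single point $Y_z$.
\end{theorem}

We deduce this from:

\begin{proposition}\label{prop:dense}
The subset $G$ is dense in $\Ms$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Two points with the same period lie on two local sections of $\Per$ over a common ball. By Proposition \ref{prop:dense}, each of these agrees with $z\mapsto Y_z$ on a dense open subset of that ball. So the two points are inseparable. The converse holds because $\Ds$ is separated. The second assertion now follows from Corollary \ref{cor:section}.

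The complex structures on a compact manifold form a second countable space, so by Kuranishi's theorem countably many charts cover $\Ms$. In each of these the complement of $G$ is nowhere dense, and this gives the last assertion.
\end{proof}

\subsection*{Fibrations on the general member}
Let us call an open subset of a possibly non-separated complex manifold \emph{large} if it meets every nonempty connected open subset in a nonempty connected set. The complement of a nowhere dense closed analytic subset is large. Largeness is a local property, it passes to bigger open subsets, and a large subset of a large subset is large. We shall use two principles for a connected manifold, neither of which requires it to be separated. The first is that a closed analytic subset with an interior point is everything. The second is:
\begin{itemize}
\item[$(*)$] Let $U$ be open. If every point has a neighborhood in which $U$ is either empty or large (resp.\ dense), then $U$ is either empty or large (resp.\ dense).
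\end{itemize}

\begin{lemma}\label{lemma:fibration}
Locally on a large subset of $\Ms$, the Kuranishi family is a Lagrangian family with a core, for which $\varphi^*h$ is the given class $f\in H$.
\end{lemma}
\begin{proof}
Remove from $\Ms$ the analytic subset where $h^1(\cO)$ or $h^2(\cO)$ exceeds its generic value. On what remains, $h^1(\cO)=0$ and the spaces $H^2(\cO)$ form a vector bundle. The section of this bundle defined by $f$ vanishes on $G$, and hence everywhere. So on each member, $f$ is the class of a unique line bundle $L$, and locally these come from a line bundle on the family.

Next we remove, in this order, the locus where $h^0(L)>n+1$, the locus where $L$ has a base point, and the locus where the resulting map $\varphi$ to $B$ has a fiber of dimension $>n$. Each of these is a closed analytic subset of what was left, and each misses $G$. So we are left with a large subset $\Ms'$, over which $\varphi$ is flat. The smooth fibers are Lagrangian by analytic continuation from $G$. Their number of components is locally constant, hence equal to one, and then all fibers are connected by Stein factorization.

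Let $U\subset\Ms'$ be the set of members that have a core. It is open. It is nonempty by Proposition \ref{prop:link}, because cores extend to nearby members of $G$. We must show that it is large.

Let $T\subset\Ms'$ be a ball over which we have a Lagrangian family $\cY$, and let $j:\cY^{\rm sm}\subset\cY$. The free abelian sheaf $\ZZ[\Pi]$ on $\Pi$ is $R^{2n}\varphi_*j_!\ZZ$. So it is constructible in the complex-analytic sense, and the same holds for its direct image on $T$ \cite[\S8.5]{ks}. That direct image is therefore locally constant on a large subset $T_1\subset T$. Let $T'\subset T_1$ be a ball which contains a point $t$ of $U$. A core of $Y_t$ extends to a section $x$ of $\ZZ[\Pi]$ over $B\times T'$.

The set of points where the germ of $x$ is not in $\Pi$ is closed. On a stratum along which $\ZZ[\Pi]$ is locally constant, so is $\Pi$: the elements of a stalk of $\Pi$ extend to local sections, and these remain a basis along the stratum. Our closed set is thus a union of connected components of strata, and hence is analytic. Its image in $T'$ is an analytic subset which misses $t$, and the complement of this image lies in $U$. So $U\cap T'$ is large in $T'$. By $(*)$ applied to $T_1$, the set $U\cap T$ is empty or large in $T$. Now apply $(*)$ to $\Ms'$.
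\end{proof}

\subsection*{Continuation of isomorphisms}
We use the following descendant of the theorems of Matsusaka--Mumford and Burns--Rapoport.

\begin{proposition}[Looijenga {\cite[Prop.\ 2.3(iii)]{loo}}]\label{prop:loo}
Suppose given two families of hyperk\"ahler manifolds over a simply connected complex manifold, and an isomorphism of their variations of Hodge structure in degree two. Assume that it matches two flat classes which are K\"ahler on every fiber. If at one point it is induced by an isomorphism of the fibers, then that isomorphism extends to the families. $\square$
\end{proposition}

The next lemma makes no K\"ahler assumption on the family $\cZ$.

\begin{lemma}\label{lemma:continuation}
Let $T$ be a connected separated complex manifold, $\cX_T$ the pull-back of $\cX$ under a holomorphic map $T\to\Sg^\circ$, and $\cZ\to T$ any family. Let $\psi:\cZ\cong\cX_T$ be an isomorphism over a nonempty open subset $V\subset T$. Then there are a connected manifold $\tilde T$, a local isomorphism $\tilde T\to T$ with dense image, and an isomorphism of the two families over $\tilde T$ which agrees with $\psi$ on a nonempty open subset.
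\end{lemma}
\begin{proof}
We may assume that $T$ is simply connected and that $V$ is a small ball. Then $\psi$ identifies the second cohomology groups of the two families over all of $T$. Let $\lambda$ be the class of a line bundle on $\cX_T$ which is ample on every fiber and very ample over $V$.

We argue for $\cZ$ as at the start of the previous proof. Off the jumping loci of $h^1(\cO)$ and $h^2(\cO)$, the class $\lambda$ comes from a line bundle. We remove the jumping locus of its $h^0$, and then the analytic subset where it is not very ample. This leaves a large subset of $T$, and we let $\tilde T$ be its universal cover. The members of $\cZ$ over $\tilde T$ are projective deformations of hyperk\"ahler manifolds, and hence hyperk\"ahler \cite{beau}. The period maps of the two families agree on an open subset of $\tilde T$ and so everywhere. Thus Proposition \ref{prop:loo} extends $\psi$ from one fiber to all of $\tilde T$. The extension agrees with $\psi$ near that fiber, because the $X_t$ have no nonzero vector fields.
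\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
The large subset of Lemma \ref{lemma:fibration} meets $\Per^{-1}(\Ds^\reg)$ in a large, hence connected, subset of $\Ms$. Let $T$ be a small ball in this intersection. By $(*)$ it suffices to show that if $G$ meets $T$, then $G$ is dense in $T$.

Over $T$ we have two marked Lagrangian families with the same period map. One is the Kuranishi family $\cY$, with a core $S$. The other is $(Y_z)_{z\in\Per(T)}$, which has the form $\cX_T^P$ for a $\cP$-torsor $P$. Since $G$ meets $T$, completeness gives an isomorphism $\chi:\cY\cong\cX_T^P$ of marked families over a nonempty open subset $V$. It respects $f$, and so it respects the fibrations up to a change of coordinates on $B$. It takes flows to flows. So it takes $S$ to an $\cF$-torsor of local sections of $P$, that is, to a reduction of $P$ to $\cF$.

Consider the family $\cZ:=\cY^{-S}$, which is defined over all of $T$. By what we just saw, $\chi$ induces an isomorphism $\cZ\cong\cX_T$ over $V$. Lemma \ref{lemma:continuation} continues it over some $\tilde T$. The continuation still respects $f$. So after a change of coordinates on $B$, depending holomorphically on the point of $\tilde T$, it is an isomorphism over $B\times\tilde T$. It turns the flows of $\cZ$ into translations of $\cX_{\tilde T}$. Hence $S$ induces a $\cP$-torsor $P'$ on $B\times\tilde T$, and over $\tilde T$ we have
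\[
\cY=\cZ^S\cong\cX_{\tilde T}^{P'} .
\]

On a nonempty open subset of $\tilde T$, the isomorphism $\chi$ is now given by an isomorphism $P'\cong P$. This is a trivialization of $P'-P$, and so it gives an isomorphism $\cX_{\tilde T}^{P'-P}\cong\cX_{\tilde T}$ over that subset. We apply Lemma \ref{lemma:continuation} once more and continue this isomorphism over some $\hat T\to\tilde T$. By analytic continuation it still commutes with the projections to $B$. The zero section of $\cX$ thus yields a section of $\cX_{\hat T}^{P'-P}$, which extends the given trivialization.

We conclude that $\chi$ continues to an isomorphism $\cY\cong\cX^P_{\hat T}$ over $\hat T$. It respects the markings, because $\hat T$ is connected. So the image of $\hat T$, which is dense in $T$, lies in $G$.
\end{proof}

\section{Unmarked manifolds and other questions}
The group $\operatorname{O}(H,q)$ acts on marked manifolds by changing the marking. The stabilizer of $\Ms$ is the \emph{monodromy group}. For a hyperk\"ahler manifold the corresponding group has finite index, which is why the marked Torelli theorem has an unmarked version with finite ambiguity \cite{verb, loo}. In the present case the Hodge structure remembers the abelian surface, but not the type of the twist.

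\begin{theorem}\label{thm:unmarked}
Let $z\in\Ds$ lie outside a suitable meagre subset. Then there are infinitely many members of $\Ms$, no two of them bimeromorphic, whose integral second cohomology is Hodge isometric to that of $Y_z$. The monodromy group has infinite index in $\operatorname{O}(H,q)$.
\end{theorem}

The proof rests on:

\begin{lemma}\label{lemma:bimer}
Suppose that $A_t$ has Picard number one. Then there is a finite group acting on $W$ with the following property: if two twists $X_t^{P_1}$ and $X_t^{P_2}$ occur in $\Ms$ and are bimeromorphic, then the types of $P_1$ and $P_2$ lie in the same orbit.
\end{lemma}
\begin{proof}
The N\'eron--Severi lattice of $X_t$ is hyperbolic of rank two, so an isometry of it which fixes the isotropic vector $f$ is the identity. The birational automorphisms of $X_t$ which preserve $f$ and the zero section therefore preserve an ample class. So they are biregular and form a finite group. This group acts on $H^1(B,\cP_t)$ and on its quotient $W$, and we show that it has the stated property.

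A divisor on $X_t$ which does not dominate $B$ is orthogonal to $f$, so its class is a multiple of $f$. By Zariski's lemma it is a union of fibers. As $X_t$ has a section, the fibers are irreducible outside a subset of $B$ of codimension $\ge2$. Hence the complement of the orbit of the zero section under the flows lies in an algebraic subset of codimension $\ge2$.

If $\alpha$ is the class of a line bundle on $X_t^{P_i}$, then $\int\alpha\sigma^n\bar\sigma^{n-1}=0$ for reasons of type, so that $q(\alpha,\sigma)=0$. By Lemma \ref{lemma:twist} and the assumption on $A_t$, this forces $\alpha\in\QQ f$. So an effective divisor on $X_t^{P_i}$ misses the general fiber, and is therefore pulled back from $B$.

Let $\psi:X_t^{P_1}\dashrightarrow X_t^{P_2}$ be bimeromorphic. It is an isomorphism in codimension one, because the canonical bundles are trivial. By the preceding paragraph it covers a projective transformation of $B$. It preserves the symplectic forms up to a scalar, and so it intertwines the flows by means of an automorphism of the vector bundle $\Omega_B$ which preserves $\Gamma$. This automorphism acts on the orbit of the zero section, and so it defines an element of our finite group. After pulling back $P_2$ by that element, we may assume that $\psi$ is a map over $B$ which commutes with the flows.

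Then $\psi$ is holomorphic along the general fiber and commutes with the translations of that fiber. So it defines a meromorphic section of $X_t^{P_2-P_1}$. Hence $P_2-P_1$ is trivial on $B\smallsetminus Z$ for an algebraic subset $Z$ of codimension $\ge2$. Let $w'$ be its type. Then $\kappa_{w'}$ vanishes on $B\smallsetminus Z$, so that the restriction of $\delta_{w'}$ to $c^{-1}(B\smallsetminus Z)$ comes from $H^3(B\smallsetminus Z;\QQ)$. That group has no classes of weight $3$, because $H^3(B;\QQ)=0$. By strictness the restriction of $\delta_{w'}$ is zero. But $H^3(\cC_t;\QQ)$ embeds in $H^3(c^{-1}(B\smallsetminus Z);\QQ)$, since $c^{-1}Z$ has codimension $\ge2$. So $w'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unmarked}]
The paramodular group $\operatorname{Sp}(W,\eta)$ acts on $H_\QQ=\QQ f\oplus\Lambda_\QQ$, with $f$ fixed, and hence on $\Ds$. A subgroup $\Delta$ of finite index preserves $H$. Choose $z=(t,u)$ such that $A_t$ has Picard number one and such that $\Per^{-1}(gz)=\{Y_{gz}\}$ for all $g\in\Delta$. By Theorem \ref{thm:main}, this only excludes a meagre subset.

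The manifolds $Y_{gz}$ have Hodge isometric second cohomology. Under the isomorphism $A_{gt}\cong A_t$, the manifold $Y_{gz}$ becomes a twist of $X_t$ of type $g^{-1}w$. Since $w\neq0$, its $\Delta$-orbit is infinite, and so the first assertion follows from Lemma \ref{lemma:bimer}.

If $g\in\Delta$ lies in the monodromy group, then changing the marking of $Y_z$ by $g$ gives a point of $\Ms$ with period $gz$, so that $Y_z\cong Y_{gz}$. By Lemma \ref{lemma:bimer}, such $g$ move $w$ in a finite set. They therefore form a subgroup of infinite index in $\Delta$, and the second assertion follows.
\end{proof}

Two parts of the hyperk\"ahler theory are not addressed by our argument.

\begin{question}
Are inseparable points of $\Ms$ bimeromorphic? The proof of Proposition \ref{prop:dense} continues isomorphisms around the special members, but gives no control over their limits.
\end{question}

\begin{question}
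What exactly is the image of $\Per$? In particular, which of the hypersurfaces of $\Ds$ that lie over $\Sg\smallsetminus\Sg^\circ$ does it meet?
\end{question}

\end{document}
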